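# Instanton moduli spaces are Coulomb branches

Claude

*Autonomous unpublished manuscript*

**Abstract.** Let $G$ be a simply connected almost simple complex group. We prove that the Uhlenbeck spaces of framed $G$-bundles on $\mathbb C^2$ and on $\mathbb C^2/\mathbb Z_k$ are the Coulomb branches of the corresponding framed affine quivers. In particular they are irreducible and normal. We give generators for their coordinate rings and prove the monopole formula for their characters. We also identify the Coulomb branch of every unframed loop-free quiver with the affine closure of a space of based maps to a Kac–Moody flag scheme.

## 1. Introduction

Spaide [Sp] constructs symplectic structures on spaces of framed maps. His two main examples are monopoles (based maps from $\mathbb P^1$ to a flag variety) and instantons (framed $G$-bundles on $\mathbb P^2$). The construction does not tell us which symplectic varieties these are, what their functions are, or how to quantize them.

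For monopoles, Braverman, Finkelberg and Nakajima answered these questions by identifying the moduli spaces with Coulomb branches [BFN2]. The corresponding statement for instantons goes back to three-dimensional mirror symmetry [IS, dBHOO]. It was conjectured for all simple groups in [CFHM] and for orbifolds in [N1, Me]; see also [BFN2, Fi]. We prove it here.

### Notation

We work over $\mathbb C$. Let $G$ have maximal torus $T$, rank $r$, highest root $\theta$ and dual Coxeter number $h^\vee$. Let $\alpha_i,\alpha_i^\vee$ ($0\le i\le r$) be the affine simple roots and coroots, and put $a_{ij}=\langle\alpha_i^\vee,\alpha_j\rangle$. A bar denotes the finite part.

An affine coweight of level $k$ is a triple $\nu=(k,\bar\nu,n)$ with $\bar\nu\in X_*(T)$ and $n\in\mathbb Z$. Put $\nu_i=\langle\nu,\alpha_i\rangle$, so that $\nu_0=k-\langle\bar\nu,\theta\rangle$. Put $\delta=(0,0,1)=\alpha_0^\vee+\theta^\vee$.

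Fix $k\ge1$ and dominant coweights $\lambda,\mu$ of level $k$. Write $\lambda-\mu=\mathbf v=\sum v_i\alpha_i^\vee$ and $|\mathbf v|=\sum v_i$. The group $\Gamma$ of $k$-th roots of unity acts on the plane by $(x,y)\mapsto(\zeta x,\zeta^{-1}y)$.

Following [BF], let $\mathrm{Bun}^\lambda_\mu$ be the moduli space of $\Gamma$-equivariant $G$-bundles on $\mathbb P^2$, framed along the line at infinity, such that $\zeta$ acts on the framing by $\zeta^{\bar\mu}$, acts at the origin by a conjugate of $\zeta^{\bar\lambda}$, and

$$c_2=kv_0+\tfrac12\big((\bar\lambda,\bar\lambda)-(\bar\mu,\bar\mu)\big).\tag{1}$$

Here $(\theta^\vee,\theta^\vee)=2$. This space is open and closed in a $\Gamma$-fixed locus of the space of all framed bundles. It is therefore smooth and inherits the symplectic form of [Sp, §4].

Let $\mathcal U^\lambda_\mu$ be its closure in the Uhlenbeck space $\mathcal U_G^{c_2}$ of [BFG]. Uhlenbeck spaces always carry their reduced structure. For $k=1$ and $\mathbf v=d\delta$, the space $\mathcal U^\lambda_\mu$ is $\mathcal U^d_G$ itself.

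The torus $T\times(\mathbb C^*)^2$ acts on these spaces. Let $q_1,q_2$ be the weights of $x,y$, and put $q=q_1q_2$.

Let $\mathcal A(\mathbf v,\lambda)$ be the Coulomb branch algebra of the quiver with Cartan matrix $(a_{ij})$, dimensions $v_i$ and framings $\lambda_i$. It is defined in [BFN1] for symmetric matrices and in [NW] in general. We use the following notation for it.

- $S$ is a set with $v_i$ elements of colour $i$, and $\mathfrak S=\prod\mathfrak S_{v_i}$.
- For $b,c\in S$, the symbols $a_{bc},\lambda_b,\mu_b,\bar\alpha_b$ refer to the colours of $b$ and $c$.
- A vector $m\in\mathbb Z^S$ is *dominant* if it is weakly decreasing in each colour.
- $\mathfrak S_m$ is the stabilizer of $m$, and $H_m(q)$ is the Hilbert series of $\mathbb C[w_b:b\in S]^{\mathfrak S_m}$.

Finally, with sums over unordered pairs, put

$$2\Delta(m)=\sum_b\lambda_b|m_b|+\sum_{\text{different colours}}|a_{bc}m_c-a_{cb}m_b|-2\sum_{\text{same colour}}|m_b-m_c|.$$

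### Results

**Theorem A.** The space $\mathrm{Bun}^\lambda_\mu$ is nonempty if and only if all $v_i\ge0$. In that case:

1. $\mathrm{Bun}^\lambda_\mu$ is irreducible of dimension $2|\mathbf v|$.
2. $\mathcal U^\lambda_\mu$ is normal, and $\mathbb C[\mathcal U^\lambda_\mu]=\mathbb C[\mathrm{Bun}^\lambda_\mu]\cong\mathcal A(\mathbf v,\lambda)$ as graded Poisson algebras.
3. Let $V$ be a faithful representation of $G$. If $G$ is not simply laced, take $V$ restricted from the simply laced group that folds to $G$. Then this algebra is generated by the functions $\operatorname{tr}B_1^nB_2^{n'}$ and the entries of $JB_1^nB_2^{n'}I$, where $(B_1,B_2,I,J)$ are the ADHM data of the vector bundle associated with $V$.
4. Its character is
$$\sum_{m\ \mathrm{dominant}}q^{\Delta(m)}H_m(q)\prod_{b\in S}\Big(e^{\bar\alpha_b}(q_1/q_2)^{\mu_b/2}\Big)^{m_b}.$$

For $k=1$, part 4 is a closed formula for the $K$-theoretic Nekrasov partition function of pure gauge theory. It holds for every instanton number and every $G$, including the exceptional groups.

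By part 2, the quantized Coulomb branch quantizes $\mathcal U^\lambda_\mu$, and $\mathcal U^\lambda_\mu$ carries a flat integrable system. For simply laced $G$ it has symplectic singularities, by [Be].

The second theorem concerns any symmetrizable Cartan matrix in which, for adjacent $i,j$, one of $a_{ij},a_{ji}$ divides the other. This includes all symmetric and all affine matrices.

**Theorem B.** Let $X^{\mathbf v}$ be the space of based maps of degree $\mathbf v$ from $\mathbb P^1$ to the Kashiwara flag scheme. Then $\mathbb C[X^{\mathbf v}]\cong\mathcal A(\mathbf v,0)$, and $X^{\mathbf v}$ is an open subvariety of the Coulomb branch. In particular, the factorization map $X^{\mathbf v}\to\mathbb A^S/\mathfrak S$ is flat.

### Previous results

- For Dynkin quivers, Coulomb branches are monopole spaces and generalized affine Grassmannian slices [BFN2, NW].
- Framed affine quivers were settled in type $A$ by Nakajima and Takayama, using bow varieties [NT]. Nakajima [N2] explains the obstacle in general type: the standard criterion requires normality and flatness on the instanton side, and these were not known.
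- Normality of $\mathcal U^d_G$ was left open in [BFG]. In type $A$ it follows from the ADHM description and [CB].
- Connectedness of $\mathrm{Bun}^\lambda_\mu$ was conjectured in [BF, §4].
- Unframed simply laced affine quivers are treated in [BFN2, Theorem 3.22] under a normality hypothesis.
- For arbitrary loop-free quivers, Theorem B was predicted in [Fi]. Its flatness assertion is [BFG, Conjecture 2.27], proved there in finite and affine types.

### Method

The pencil of conics $xy=z$ turns a framed bundle into a section of a smooth stack over the $z$-line. Such sections satisfy a transversality principle, so their functions can be computed in a few explicit charts. This identifies $\mathbb C[\mathrm{Bun}^\lambda_\mu]$ without assuming flatness or normality (§§3–4). Normality then follows from a Hilbert series count at large instanton number (§5).

Several ideas come from earlier work. The two charts of §4 are a geometric form of Teleman's gluing [Te]. Section 5 uses the embeddings of Muthiah and Weekes [MW1], their observation that Hua's formula computes a limit of the monopole formula [MW2], and the folding of [BFN2, §4].

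## 2. The Coulomb branch algebra

In §§2–3 the Cartan matrix is as in Theorem B.

Let $P$ be the variety of tuples $(Q_i,R_i)$ of polynomials in $z$, where $Q_i$ is monic of degree $v_i$, $\deg R_i<v_i$, and $Q_i,R_i$ are coprime. Let $P^\circ$ be the open set where the $Q_i$ are pairwise coprime. Let $P^{\circ\circ}\subset P^\circ$ be the open set where all $Q_i(0)\ne0$.

Write $w_b$ for the roots of the $Q_i$. For $b$ of colour $i$, put

$$u_b=R_i(w_b),\qquad \rho_b=u_b/Q_i'(w_b)=\operatorname{Res}_{w_b}(R_i/Q_i).$$

Every $f\in\mathbb C[P^{\circ\circ}]$ is uniquely a finite sum $\sum_m f_m(w)u^m$. The coefficients have poles only along hyperplanes $w_b=w_c$ and $w_b=0$. Define, up to sign,

$$c_m=\prod_b w_b^{\max(0,-\lambda_bm_b)}\prod_{\text{different colours}}(w_b-w_c)^{\max(a_{bc}m_c,\,a_{cb}m_b)}\prod_{\text{same colour}}(w_b-w_c)^{-|m_b-m_c|}.$$

The next proposition restates results of [BFN1, §§4–6] and [NW, §§2–3]. Compare also [Web].

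**Proposition 1.**

(i) $\mathcal A(\mathbf v,\lambda)$ is a finitely generated normal domain, free over $\mathbb C[w]^{\mathfrak S}$.

(ii) It is the algebra of those $f\in\mathbb C[P^{\circ\circ}]$ such that, for all $m$,

$$\operatorname{ord}_{w_b-w_c}f_m\ge\max(a_{bc}m_c,a_{cb}m_b)\quad\text{for }b,c\text{ of different colours},\tag{2}$$

$$\operatorname{ord}_{w_b}f_m\ge\max(0,-\lambda_bm_b)\quad\text{for all }b.\tag{3}$$

(iii) For dominant $m$ and $h\in\mathbb C[w]^{\mathfrak S_m}$, it contains an element $M_{m,h}$ whose exponents lie in the convex hull of $\mathfrak Sm$ and whose $u^m$-coefficient is $hc_m$. Any such family of elements spans the algebra.

We recall how the cited results give this form. The algebra embeds in that of the pure gauge theory, which is $\mathbb C[P]$ by the rank one case of [BFN2, Theorem 3.1]. Write $\mathsf u_b$ for the coordinates in this embedding. The embedding is an isomorphism away from the weight hyperplanes of the matter representation.

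At the generic point of a weight hyperplane, the algebra agrees with the algebra of the maximal torus, after base change to $\mathbb C[w]$. The latter has a basis $e_m\mathsf u^m$. Here $e_m$ is the product of the factors $w_b^{\max(0,-\lambda_bm_b)}$ and, for each arrow from the colour of $c$ to the colour of $b$, the factor

$$(w_b-w_c)^{\max(0,\,a_{cb}m_b-a_{bc}m_c)}.$$

Multiple edges count as one valued arrow. A free module is the intersection of its localizations at height one primes, so these local conditions determine the algebra. The substitution

$$u_c=\mathsf u_c\prod_{j\to i}Q_i(w_c)^{-a_{ij}}\qquad(c\text{ of colour }j)$$

is an automorphism of $P^\circ$ and turns the conditions into (2) and (3). Part (iii) is the Schubert filtration of [BFN1, §6(i)]. The last factor of $c_m$ is the inverse Euler class of the tangent space to the Schubert cell.

## 3. Based maps

### Transversality

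Let $\mathcal X\to\mathbb A^1$ be a smooth morphism from an algebraic stack with affine diagonal. Suppose it has a section $o$ that is an open immersion. The *support* of a section over $\mathbb A^1_C$, for a $\mathbb C$-algebra $C$, is the closed set where it leaves the image of $o$.

Let $\operatorname{Sec}(\mathcal X)$ parametrize the sections whose support is finite over $C$. Sections with disjoint supports can be glued, because each is uniquely isomorphic to $o$ off its support.

**Lemma 2.** $\operatorname{Sec}(\mathcal X)$ is a smooth algebraic space. For every finite subscheme $Z\subset\mathbb A^1$, restriction to the stack of sections over $Z$ is a smooth morphism.

*Proof.* Glue $\mathcal X$ to $\mathbb P^1$ along $o(\mathbb A^1)$. Then $\operatorname{Sec}(\mathcal X)$ is the stack of sections of the result over $\mathbb P^1$. It is algebraic and locally of finite type by [HR]. An automorphism of a section is trivial off the support, and hence trivial because the diagonal is separated.

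Let $C'\to C$ be a square-zero extension. A section over $\mathbb A^1_C$ and a compatible section over $Z_{C'}$ glue to a section over their scheme-theoretic union. The affine scheme $\mathbb A^1_{C'}$ is a square-zero thickening of this union. Since $\mathcal X\to\mathbb A^1$ is smooth, the section extends, and its support is unchanged. This proves both smoothness assertions, the first by taking $Z=\emptyset$. ∎

### The quotient of the flag scheme

Let $\mathcal B$ be the Kashiwara flag scheme, $U^-$ the completed negative unipotent group, and $\mathcal Y=[U^-\backslash\mathcal B]$. We use the standard structure of $\mathcal B$ [Ka, KS].

On each quasi-compact invariant open set, a sufficiently deep congruence subgroup of $U^-$ acts freely with smooth quotient of finite type. Thus $\mathcal Y$ is a smooth irreducible algebraic stack with affine diagonal. Its points are the elements of the Weyl group, and the codimension of a point is its length. The identity is an open point without automorphisms. Its complement is the union of the Schubert divisors $D_i$.

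Let $\eta_i$ be a highest weight vector of the $i$-th fundamental representation. The $\eta_i$-coefficient of $g\eta_i$ cuts out $D_i$. Let $\chi_i(g)$ be the $f_i\eta_i$-coefficient divided by the $\eta_i$-coefficient. Then $\chi_i(ug)=\chi_i(u)+\chi_i(g)$ for $u\in U^-$. Hence the polar part of $\chi_i$ is well defined on $\mathcal Y$.

Let $\varphi_i$ be the $i$-th root homomorphism from $SL_2$, and put $n_i(p)=\varphi_i\begin{pmatrix}p&-1\\1&0\end{pmatrix}$. Finite-dimensional Schubert cells are transversal to the $U^-$-orbits. So the maps

$$p\mapsto n_i(p),\qquad(p,p')\mapsto n_i(p)n_j(p')\quad(i\ne j)$$

are smooth charts of $\mathcal Y$ at $s_i$ and $s_is_j$. In both charts $D_i=\{p=0\}$ and $\chi_i=1/p$. In the second chart,

$$D_j=\{p'=0\},\qquad\chi_j=p^{-a_{ij}}/p'.\tag{4}$$

Indeed, $n_j(p')\eta_j=p'\eta_j+f_j\eta_j$. The group $\varphi_i(SL_2)$ fixes $\eta_j$, and $f_j\eta_j$ is a highest weight vector of weight $-a_{ij}$ for it.

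A $U^-$-torsor on $\mathbb P^1$ that is trivialized at $\infty$ is uniquely trivial, also in families. Therefore $X^{\mathbf v}$ is the part of $\operatorname{Sec}(\mathbb A^1\times\mathcal Y)$ where $\deg\phi^*D_i=v_i$. Let $Q_i$ be the monic equation of $\phi^*D_i$, and let $R_i/Q_i$ be the polar part of $\phi^*\chi_i$.

### Proof of Theorem B

**The open part.** Let $X^\circ\subset X^{\mathbf v}$ be the locus where the $Q_i$ are pairwise coprime. It consists of the maps meeting only points of length at most one. Such a map is glued from maps to the open substacks $\{1,s_i\}=[\mathbb G_a\backslash\mathbb P^1]$, where $\chi_i$ is the coordinate on $\mathbb P^1$.

A map from the affine line to $[\mathbb G_a\backslash\mathbb P^1]$ with pole divisor $Q_i$ is a reduced fraction $R_i/Q_i$ modulo polynomials. This holds over any base ring. Hence $X^\circ\cong P^\circ$.

**Codimension two.** We apply Lemma 2. For fixed $z_0$, the condition that $\phi(z_0)$ have length at least three has codimension at least three. On the open substack of length at most two, $\sum D_i$ has normal crossings. There, contact of order at least $n$ with $\sum D_i$ has codimension $n$ in the space of jets. Conditions at distinct points are independent.

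Now let the points vary. Outside a subset of codimension at least two in $X^{\mathbf v}$, the map $\phi$ meets only points of length at most two, and $\prod Q_i$ has simple roots apart from at most one double root. The same count shows that $X^\circ$ is dense. Thus $X^{\mathbf v}$ is irreducible of dimension $2|\mathbf v|$.

**Every $f\in\mathcal A(\mathbf v,0)$ is regular on $X^{\mathbf v}$.** For $\lambda=0$, condition (3) says exactly that $f\in\mathbb C[P^\circ]$. Since $X^{\mathbf v}$ is smooth, it remains to check regularity near a map $\phi$ as above with a single coincidence $w_b=w_c$, of colours $i\ne j$.

We may assume $\phi(w_b)=s_is_j$. Work analytically near $\phi$, and lift the universal map near $z=w_b$ to the second chart. Then $p$ and $p'$ are unit multiples of $z-w_b$ and $z-w_c$. By (4), $u_c$ is a unit times $(w_c-w_b)^{-a_{ij}}$, and all the other $u$'s are units. By (2), each term $f_mu^m$ is regular.

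**Every regular function lies in $\mathcal A(\mathbf v,0)$.** Let $f\in\mathbb C[X^{\mathbf v}]\subset\mathbb C[P^\circ]$, and fix $b,c$ of colours $i\ne j$. Let $w$ range over the complement of all diagonals other than $w_b=w_c$, and let $t\in(\mathbb C^*)^S$. Glue the maps

$$n_i\big(t_b(z-w_b)\big)\,n_j\big(t_c(z-w_c)\big),\qquad n_{\operatorname{colour}(b')}\big(t_{b'}(z-w_{b'})\big)\quad(b'\ne b,c).$$

This gives a family in $X^{\mathbf v}$ with

$$\rho_c=t_c^{-1}\big(t_b(w_c-w_b)\big)^{-a_{ij}},\qquad\rho_{b'}=t_{b'}^{-1}\quad(b'\ne c).$$

Distinct monomials $u^m$ pull back to distinct monomials in $t$. Regularity of the pullback of $f$ therefore gives $\operatorname{ord}_{w_b-w_c}f_m\ge a_{ij}m_c$. Exchanging $b$ and $c$ gives the other half of (2).

We have shown that $\mathbb C[X^{\mathbf v}]=\mathcal A(\mathbf v,0)$.

The space $X^{\mathbf v}$ is a separated scheme of finite type [BFG, §2 and Appendix]. The coefficients of the Plücker polynomials of a based map are regular functions, and they separate points. So $X^{\mathbf v}\to\operatorname{Spec}\mathcal A(\mathbf v,0)$ is injective and birational. It is an open immersion by Zariski's main theorem. Flatness follows from Proposition 1(i). ∎

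## 4. Functions on the space of framed bundles

We return to affine type.

### Level structures

Let $\nu$ be dominant of level $k$. A *$\nu$-frame* of an equivariant bundle is a section $f$ with $\zeta\cdot f(p)=f(\zeta p)\zeta^{\bar\nu}$. The bundle has *type $\nu$* at a fixed point if its fibre there has a $\nu$-frame. Every equivariant bundle has some type at each fixed point [BF, §3].

Let $L_\nu$ be the centralizer of $\bar\nu(\Gamma)$. It is connected because $G$ is simply connected. The positive affine roots orthogonal to $\nu$ determine a Borel subgroup $B_\nu\subset L_\nu$. Let $U^-_\nu$ be the opposite unipotent subgroup.

Consider a $\Gamma$-curve with two smooth fixed points $0,\infty$ and local coordinates $s$ at $0$ and $s^{-1}$ at $\infty$, where in both cases $s(\zeta p)=\zeta s(p)$. A *$\nu$-level structure* consists of a $B_\nu$-orbit of $\nu$-frames of the fibre at $0$ and a $U^-_\nu$-orbit of $\nu$-frames of the fibre at $\infty$. A $\nu$-frame is *adapted* if its values at the marked points lie in these orbits.

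The map $h(t)\mapsto s^{\bar\nu}h(s^k)s^{-\bar\nu}$ puts the affine root space of $\beta$ in degree $\langle\nu,\beta\rangle$. Because $\nu$ is dominant, it makes the following identifications:

- the Iwahori subgroup becomes the group of equivariant $g\in G[[s]]$ with $g(0)\in B_\nu$;
- $U^-$ becomes the group of equivariant $g\in G[[s^{-1}]]$ with $g(\infty)\in U^-_\nu$.

This is the usual dictionary between equivariant and parahoric bundles [BS]. It has two consequences, both valid in families.

**Change of type.** Near the marked points, reglue the bundle by replacing each adapted frame $f$ with $fs^{\bar\nu-\bar\nu'}$. This is an equivalence from bundles with $\nu$-level structure to bundles with $\nu'$-level structure. It changes nothing away from the marked points.

**A model for $\mathcal Y$.** The scheme $\mathcal B$ parametrizes $G$-bundles on $\mathbb P^1_t$ with a Borel reduction at $0$ and a formal trivialization at $\infty$. Hence $\mathcal Y$ is the stack of equivariant bundles on $\mathbb P^1_s$ with $\nu$-level structure. Its open point is the bundle with an adapted global frame. Express that frame in terms of an adapted frame near $\infty$. Then $\chi_i$ is the coefficient of $s^{-\nu_i}\bar f_i$ in the logarithm of the transition function, where $\bar f_i\in\mathfrak g$ is the Chevalley vector of weight $-\bar\alpha_i$.

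### The conic bundle

Let $\Sigma$ be the blow-up of $\mathbb P^1_x\times\mathbb P^1_y$ at $(0,\infty)$ and $(\infty,0)$, with exceptional curves $\sigma_0$ and $\sigma_\infty$. The function $z=xy$ makes $\Sigma$ a conic bundle over $\mathbb P^1$.

The curves $\sigma_0,\sigma_\infty$ are sections, fixed pointwise by $\Gamma$. The fibre over $0$ is the union of the two axes. The fibre over $\infty$ is the strict transform of $D=\{x=\infty\}\cup\{y=\infty\}$. Over $\mathbb A^1_z$ we use $s=y^{-1}$ near $\sigma_0$ and $s=x$ near $\sigma_\infty$.

For bundles with $\nu$-level structure on the fibres, having an adapted global frame is an open condition, and this frame is unique. Indeed, having a global $\nu$-frame is an open condition since $H^1(\mathcal O)=0$. Such frames form an $L_\nu$-torsor. The level structure then gives a point of $U^-_\nu\backslash L_\nu/B_\nu$, and an adapted frame exists exactly at the open point, whose stabilizer is trivial.

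Let $\mathcal Y^\lambda\to\mathbb A^1$ be the stack of equivariant bundles on the fibres with $\lambda$-level structure, and of type $\lambda$ at the node over $0$. It has affine diagonal. It is smooth over $\mathbb A^1$, since bundles on curves are unobstructed. The bundles with an adapted global frame give an open section $o$.

The maps $(z,x)$ and $(z,y^{-1})$ to $\mathbb A^1\times\mathbb P^1$ each contract one axis. Pullback along them gives two open immersions

$$j_1,j_2:\mathbb A^1\times\mathcal Y\longrightarrow\mathcal Y^\lambda.$$

Each image consists of the bundles that are trivial on the contracted axis. Over $z\ne0$ the two fibre coordinates are related by $y^{-1}=x/z$. So the two charts have the same divisors $D_i$, and their polar parts satisfy

$$\chi_i^{(1)}=z^{\lambda_i}\chi_i^{(2)}.\tag{5}$$

Extend each $D_i$ to $\mathcal Y^\lambda$ by taking its closure. For any $\mathbf v\ge0$, let $\mathcal W^{\mathbf v}\subset\operatorname{Sec}(\mathcal Y^\lambda)$ be the part where $\deg\phi^*D_i=v_i$. We give it the rational coordinates $(Q_i,R_i)$ of the first chart.

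**Proposition 3.** $\mathcal W^{\mathbf v}$ is smooth and irreducible of dimension $2|\mathbf v|$, and $\mathbb C[\mathcal W^{\mathbf v}]=\mathcal A(\mathbf v,\lambda)$.

Here $\lambda-\mathbf v$ need not be dominant.

*Proof.* Let $\mathcal C$ be the stack of equivariant bundles on $\mathbb P^1$ of type $\lambda$ at $0$ and $\infty$. It is irreducible because $\mathcal Y$ maps onto it. Thus the trivial bundle is open and dense in $\mathcal C$.

Restriction to the two axes gives a morphism $\mathcal Y^\lambda|_{z=0}\to\mathcal C\times\mathcal C$. It is smooth, since it only forgets the level structure and the gluing at the node. Hence the bundles that are nontrivial on both axes have codimension at least two in $\mathcal Y^\lambda|_{z=0}$.

By Lemma 2, evaluation at $0$ is smooth. So outside codimension two, $\mathcal W^{\mathbf v}$ is the union of the two copies of $X^{\mathbf v}$ given by $j_1$ and $j_2$. These copies meet, which gives irreducibility and the dimension. A rational function is regular on $\mathcal W^{\mathbf v}$ exactly when it is regular on both copies.

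By (5), the coordinate change is $u_b^{(1)}=w_b^{\lambda_b}u_b^{(2)}$, an automorphism of $P^{\circ\circ}$. It replaces $f_m$ by $f_m\prod_b w_b^{\lambda_bm_b}$. By Theorem B, regularity on both copies therefore means that $f\in\mathbb C[P^{\circ\circ}]$ satisfies (2), together with

$$\operatorname{ord}_{w_b}f_m\ge0,\qquad\operatorname{ord}_{w_b}f_m+\lambda_bm_b\ge0.$$

These two inequalities are condition (3). ∎

**Proposition 4.** If $\lambda-\mu\ge0$, then $\mathrm{Bun}^\lambda_\mu\cong\mathcal W^{\lambda-\mu}$. Otherwise $\mathrm{Bun}^\lambda_\mu$ is empty.

*Proof.* Framed bundles on $\mathbb P^2$ are equivalent to bundles on $\mathbb P^1\times\mathbb P^1$ framed along $D$ [BFG, §3]. Take such an equivariant bundle, of type $\lambda$ at the origin and with a $\mu$-frame along $D$, and pull it back to $\Sigma$.

The framing supplies a $\mu$-level structure and an adapted global frame on the fibre $z=\infty$. Such a frame then exists near $z=\infty$. Changing type to $\lambda$ over $\mathbb A^1$ gives a point of $\operatorname{Sec}(\mathcal Y^\lambda)$.

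Conversely, take a point of $\mathcal W^{\mathbf v}$. Change type to $\mu$, and extend across $z=\infty$ using the unique adapted global frame $f'$. We obtain a $U^-_\mu$-torsor on $\sigma_\infty$ and a $B_\mu$-torsor on $\sigma_0$, both trivialized at $z=\infty$.

The first torsor is uniquely trivial. The second is uniquely trivial exactly when its induced $T$-torsor has degree zero. In that case the bundle is trivialized along both exceptional curves and descends to a framed bundle on $\mathbb P^1\times\mathbb P^1$. The two constructions are mutually inverse and work in families.

*The degree.* We compute it at a general point of $\mathcal W^{\mathbf v}$, using the rational section $f'$ of the $T$-torsor.

Near $z=0$ there is an adapted global $\lambda$-frame $f$, and $f'=fx^{\bar\lambda-\bar\mu}$. An adapted $\mu$-frame along $\sigma_0$ is $fy^{\bar\mu-\bar\lambda}=f'z^{\bar\mu-\bar\lambda}$. Thus $f'$ has order $\bar\lambda-\bar\mu$ at $z=0$.

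At a simple root of $Q_i$, the Gauss decomposition $n_i(p)\in U^-p^{\alpha_i^\vee}U$ shows that an adapted frame along $\sigma_0$ is $f'p^{\bar\alpha_i^\vee}$ modulo the unipotent radical. Thus $f'$ has order $-\bar\alpha_i^\vee$ there. The total degree is $\bar\lambda-\bar\mu-\bar{\mathbf v}$.

So the space of all framed bundles with these two types is the disjoint union of the $\mathcal W^{\mathbf v}$ with $\mathbf v\ge0$ and $\bar{\mathbf v}=\bar\lambda-\bar\mu$.

*The second Chern class.* It remains to prove (1) on $\mathcal W^{\mathbf v}$. The tangent space at $E$ is $H^1(\operatorname{ad}E(-D))^\Gamma$. The other cohomology groups of $\operatorname{ad}E(-D)$ vanish, and $\dim H^1=2h^\vee c_2$.

Apply the holomorphic Lefschetz formula, and subtract the same formula for the trivial bundle of type $\mu$, which has no cohomology. For $\zeta\ne1$ this gives

$$\operatorname{tr}(\zeta\mid H^1)=\frac{\operatorname{tr}_{\mathfrak g}\zeta^{\bar\mu}-\operatorname{tr}_{\mathfrak g}\zeta^{\bar\lambda}}{(1-\zeta)(1-\zeta^{-1})}.$$

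We use the identities

$$\sum_{\zeta\ne1}\frac{1-\zeta^n}{(1-\zeta)(1-\zeta^{-1})}=\frac{n(k-n)}2\quad(0\le n\le k),\qquad\sum_{\bar\beta>0}\langle\bar\nu,\bar\beta\rangle^2=h^\vee(\bar\nu,\bar\nu).$$

Averaging over $\Gamma$, we obtain

$$2|\mathbf v|=\frac{h^\vee}{k}\big(2c_2-(\bar\lambda,\bar\lambda)+(\bar\mu,\bar\mu)\big)+\sum_{\bar\beta>0}\langle\bar\lambda-\bar\mu,\bar\beta\rangle.$$

Since $\mathbf v=v_0\delta+\bar\lambda-\bar\mu$, the left side equals $2h^\vee v_0$ plus the last sum. This gives (1). ∎

### The character

In the model of type $\mu$, the polar part of the transition function at $w_b$ is $\rho_b(z-w_b)^{-1}x^{-\mu_b}\bar f_b$. Hence

$$\operatorname{wt}(w_b)=q,\qquad\operatorname{wt}(\rho_b)=q\,q_1^{\mu_b}e^{\bar\alpha_b}.\tag{6}$$

Use $\max(A,B)=\frac12(|A-B|+A+B)$ and $\mu_i=\lambda_i-\sum_jv_ja_{ji}$. The linear terms in the exponent of $q$ cancel, and $c_mu^m$ has weight

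$$q^{\Delta(m)}\prod_b\big(e^{\bar\alpha_b}(q_1/q_2)^{\mu_b/2}\big)^{m_b}.$$

By Proposition 1(iii), the character of $\mathbb C[\mathrm{Bun}^\lambda_\mu]$ is the series in Theorem A(4).

## 5. Generators

Write $\mathcal A^\lambda_\mu=\mathbb C[\mathrm{Bun}^\lambda_\mu]$, and grade it by $q_1=q_2=\tau$. Let $\mathcal G^\lambda_\mu$ be the subalgebra generated by the ADHM functions of Theorem A(3).

**Proposition 5.** $\mathcal G^\lambda_\mu=\mathcal A^\lambda_\mu$.

A framed bundle $E$ has a unique frame near $\{x=\infty\}$ that agrees with the framing on $D$, and likewise near $\{y=\infty\}$. Let $g_E$ be the transition function between these frames.

In the ADHM monad, with maps $(B_1-x,\,B_2-y,\,J)^t$ and $(y-B_2,\,B_1-x,\,I)$, the frames are

$$v\mapsto\big(0,\,-(B_1-x)^{-1}Iv,\,v\big),\qquad v\mapsto\big((B_2-y)^{-1}Iv,\,0,\,v\big).$$

So in the representation $V$ we have $g_E=1-J(B_1-x)^{-1}(B_2-y)^{-1}I$.

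Let $\mathfrak g_j\subset\mathfrak g$ be the subspace on which $\zeta^{\bar\mu}$ acts by $\zeta^j$. We call the following elements of $\mathcal G^\lambda_\mu$ the *currents*.

- For $n,n'\ge0$, the linear coordinates of the coefficient of $x^{-n-1}y^{-n'-1}$ in $\log g_E$. This coefficient lies in $\mathfrak g_{n'-n}$ and has degree $n+n'+2$.
- The traces $\operatorname{tr}B_1^nB_2^{n'}$ with $n\equiv n'\pmod k$ and $n+n'>0$. These have degree $n+n'$.

Let $H^\infty(\tau)$ be the Hilbert series of a polynomial ring on generators of these degrees. It depends only on $k$ and $\bar\mu$.

In Steps 1–5, $G$ is simply laced.

### Step 1. The Hilbert series of $\mathcal A^\lambda_\mu$ is at most $H^\infty$

All inequalities between series are coefficientwise. For a tuple $\pi=(\pi_0,\dots,\pi_r)$ of partitions, put

$$(\pi,\pi)=\sum_{i,j}a_{ij}\sum_{n,n'}\min(\pi_{i,n},\pi_{j,n'}).$$

Let $(q)_\pi$ be the product of the factors $(1-q)\cdots(1-q^n)$, where $n$ runs over the multiplicities of the nonzero parts of each $\pi_i$.

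The Kac polynomial of an affine quiver is $1$ for a real root and $q+r$ for an imaginary root. So Hua's formula [Hua, Theorem 4.9], in the form used in [MW2], reads

$$\Phi:=\sum_\pi\frac{q^{(\pi,\pi)/2}\,\xi^{|\pi|}}{(q)_\pi}=\prod_{\beta>0}\prod_{s\ge1}(1-q^s\xi^\beta)^{-\operatorname{mult}\beta}\prod_{n\ge1}\prod_{s\ge0}(1-q^s\xi^{n\delta})^{-1}.$$

Specialize to $q=\tau^2$ and $\xi_i=\tau^{\mu_i}$.

A dominant $m$ is determined by the tuples of partitions $\pi^+,\pi^-$ formed by its positive and negative entries. The identity $|A-B|=A+B-2\min(A,B)$ gives

$$2\Delta(m)=\sum_\pm\Big((\pi^\pm,\pi^\pm)+\sum_i\mu_i|\pi_i^\pm|\Big).$$

The zero entries of $m$ contribute at most $\prod_{s\ge1}(1-q^s)^{-r-1}$ to $H_m$. Hence the Hilbert series is at most

$$\Phi^2\prod_{s\ge1}(1-q^s)^{-r-1}.$$

We check that this equals $H^\infty$. The affine root spaces with $\langle\mu,\beta\rangle=j$, together with $\operatorname{Lie}T$ when $j=0$, make up $\mathfrak g_j$. So the two root products and $r$ copies of $\prod(1-q^s)^{-1}$ account for the currents of the first kind. The remaining factors account for the traces with $n>n'$, $n<n'$ and $n=n'$.

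### Step 2. Bubbling

Let $Z\subset\mathbb A^2$ be finite and $\Gamma$-stable. Let $\epsilon$ range over a neighbourhood of $0$ in $\mathbb A^1$. A family $F_\epsilon$ *degenerates to $F_0$ at $Z$* if it is a family of framed equivariant bundles defined away from $Z\times\{\epsilon=0\}$, and its member at $\epsilon=0$ is the restriction of a bundle $F_0$.

The reflexive extension of the associated vector bundle is flat in $\epsilon$. Its special fibre is torsion-free, with double dual $(F_0)_V$. The description of the map from framed sheaves to the affine ADHM variety [NY] gives, as $\epsilon\to0$,

$$g_{F_\epsilon}\to g_{F_0},\qquad\operatorname{tr}B_1^nB_2^{n'}(F_\epsilon)\to\operatorname{tr}B_1^nB_2^{n'}(F_0)+\sum_{p\in Z}l_p\,x(p)^ny(p)^{n'}.\tag{7}$$

The colength $l_p$ depends only on the family near $(p,0)$.

We use two families that degenerate to the trivial bundle.

**(a) Rescaling.** For any framed $F$, pull back by $(x,y)\mapsto(x/\epsilon,y/\epsilon)$. The two canonical frames of $F$ extend this family to $\epsilon=0$ away from the origin, and $g_F(x/\epsilon,y/\epsilon)\to1$. Here $Z=\{0\}$.

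**(b) Point instantons.** Let $Z\subset(\mathbb C^*)^2$ be a union of $e$ orbits. Choose nonzero constants $\gamma_p$ with $\gamma_{\zeta p}=\zeta^{\langle\bar\lambda,\theta\rangle}\gamma_p$. Add the framed $\mathbb G_a$-torsors on the complement of $Z$ with Čech cocycles

$$\frac{\epsilon\gamma_p}{(x-x(p))(y-y(p))}\qquad(p\in Z),$$

and induce along the root subgroup of $\theta$.

For $\epsilon\ne0$ the associated $SL_2$-bundle extends across $Z$ as a Serre extension $0\to\mathcal O\to\mathcal E\to\mathcal I_Z\to0$. It has $c_2=ke$, so $F_\epsilon\in\mathrm{Bun}^\lambda_{\lambda-e\delta}$. The local models at all points are isomorphic. Hence $l_p$ is a positive constant independent of $p$ and $Z$.

**Gluing.** Suppose $F_\epsilon\in\mathrm{Bun}^\lambda_\nu$ degenerates to the trivial bundle at $Z$. Let $E\in\mathrm{Bun}^\nu_\mu$ have support disjoint from $z(Z)\cup\{0\}$. Regard both as bundles with $\nu$-level structure on $\Sigma|_{\mathbb A^1}$.

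For small $\epsilon$, the sets of $z$ over which they lack adapted global frames are disjoint. Glue the two bundles by identifying their adapted frames on the complement of both sets. Coloured divisors add, so Proposition 4 gives a point $E*F_\epsilon\in\mathrm{Bun}^\lambda_\mu$.

The same construction works at $\epsilon=0$ away from $Z$. Hence $E*F_\epsilon$ degenerates to $E$ at $Z$, with the same colengths as $F_\epsilon$.

Below we also use that adding the same multiple of $\delta$ to $\lambda$ and $\mu$ does not change $\mathrm{Bun}^\lambda_\mu$.

### Step 3. Independence of the currents

*For every $N$ there is $e\ge0$ such that the currents of degree at most $N$ are algebraically independent on $\mathrm{Bun}^\lambda_{\mu-e\delta}$.*

First, every finite jet of an equivariant element of $\exp\big(x^{-1}y^{-1}\mathfrak g[[x^{-1},y^{-1}]]\big)$ is realized by an equivariant $g\in G[x^{-1},y^{-1}]$ with $g\equiv1$ modulo $x^{-1}y^{-1}$. By induction on degree, it suffices to realize each monomial leading term.

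For a root vector, use the exponential. For a term $\kappa\bar\beta^\vee$, where $\kappa$ is a scalar multiple of an invariant monomial, use

$$\varphi_{\bar\beta}\begin{pmatrix}1+\kappa&\kappa'\\\kappa''&\sum_{j<M}(-\kappa)^j\end{pmatrix},\qquad\kappa'\kappa''=-(-\kappa)^M.$$

For large $M$, the monomials $\kappa',\kappa''$ can be chosen divisible by $\kappa^2$ and of the required $\Gamma$-weights.

Use $g$ to glue trivial bundles on $\{x\ne0\}$ and $\{y\ne0\}$. A $G$-bundle on a punctured smooth surface extends uniquely across the puncture. We obtain $E\in\mathrm{Bun}^\nu_\mu$ for some $\nu$, with $g_E=g$. There are only countably many $\nu$. So for one of them, the currents of the first kind of degree at most $N$ define a dominant map on $\mathrm{Bun}^\nu_\mu$.

Choose $e\ge0$ with $\nu-e\delta\le\lambda$. Glue a general $E\in\mathrm{Bun}^{\nu-e\delta}_{\mu-e\delta}$ to a family (a) in $\mathrm{Bun}^\lambda_{\nu-e\delta}$. By (7), the same currents define a dominant map on $\mathrm{Bun}^\lambda_{\mu-e\delta}$.

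Now glue in a family (b) with $e'$ general orbits. In the limit, the currents of the first kind are unchanged. The traces are translated by a fixed nonzero multiple of the power sums $\sum_{p\in Z}x(p)^ny(p)^{n'}$. Finitely many nonconstant invariant power sums are algebraically independent when $e'$ is large. So all currents of degree at most $N$ together define a dominant map on $\mathrm{Bun}^\lambda_{\mu-(e+e')\delta}$.

### Step 4. Lowering the instanton number

*There is a graded surjection $\mathcal A^\lambda_{\mu-e\delta}\to\mathcal A^\lambda_\mu$ that carries $\mathcal G^\lambda_{\mu-e\delta}$ into $\mathcal G^\lambda_\mu$.*

Put

$$\rho_b^+=\rho_b,\qquad\rho_b^-=\rho_b^{-1}w_b^{\lambda_b}\prod_{c\ne b}(w_b-w_c)^{-a_{bc}}.$$

For a dimension vector $\beta$ and a polynomial $h$ symmetric in each colour, put

$$M^\pm_{\beta,h}=\sum_{K\subset S,\ |K|=\beta}h(w_K)\prod_{b\in K}\rho_b^\pm\prod_{\{b,c\}\subset K}(w_b-w_c)^{a_{bc}},$$

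where pairs are ordered by colour. Up to sign, these are the elements of Proposition 1(iii) for the orbit of $m=\pm1_K$.

Together with $\mathbb C[w]^{\mathfrak S}$ they generate the algebra [Wee]. Indeed, any dominant $m$ is the sum of the dominant vectors $1_{\{m\ge n\}}$ and $-1_{\{m\le-n\}}$ over $n\ge1$. The factor $c_m$ is multiplicative for this decomposition. The symmetric functions in these subsets, together with $\mathbb C[w]^{\mathfrak S}$, generate $\mathbb C[w]^{\mathfrak S_m}$.

Fix a general $F\in\mathrm{Bun}^\lambda_{\lambda-e\delta}$ and its family (a). For general $E\in\mathrm{Bun}^\lambda_\mu$, consider $\lim_{\epsilon\to0}f(E*F_\epsilon)$. The pairs $(w_b,\rho_b)$ of $E*F_\epsilon$ are those of $E$ together with those of $F_\epsilon$. By (6) and $\langle\delta,\alpha_i\rangle=0$, they behave as follows.

- For $b$ belonging to $E$, the function $\rho_b^\pm$ tends to its value at $E$.
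- For $b$ belonging to $F_\epsilon$, we have $w_b=\epsilon^2w_b(F)$ and $\rho_b^\pm=O(\epsilon^{2+\lambda_b})$.

Suppose $K$ meets the indices of $F_\epsilon$ in a subset of coloured size $\gamma\ne0$. Its term in $M^\pm_{\beta,h}$ is then

$$O\big(\epsilon^{\,\sum a_{ij}\gamma_i\gamma_j+\sum\lambda_i\gamma_i}\big).$$

The exponent is positive. The quadratic form is semidefinite with kernel spanned by $\delta$, and the linear form is nonnegative and takes the value $k$ on $\delta$.

Thus $M^\pm_{\beta,h}$ tends to the function of the same name on $\mathrm{Bun}^\lambda_\mu$, which is zero if $\beta\not\le\mathbf v$. The same holds for the positive-degree power sums of the $w$'s of each colour. So the limit exists for every $f$ and defines a graded surjection. By (7) with $Z=\{0\}$, it sends each ADHM generator of positive degree to the generator of the same name.

### Step 5. The simply laced case

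Fix $N$, and choose $e$ as in Step 3. In degrees at most $N$, the Hilbert series of $\mathcal G^\lambda_{\mu-e\delta}$ is at least $H^\infty$. By Step 1, the Hilbert series of $\mathcal A^\lambda_{\mu-e\delta}$ is at most $H^\infty$. So the two algebras agree in these degrees.

By Step 4, $\mathcal G^\lambda_\mu$ and $\mathcal A^\lambda_\mu$ also agree in degrees at most $N$. Since $N$ is arbitrary, they are equal.

### Step 6. Folding

Let $G=\tilde G^\sigma$, where $\tilde G$ is $SL_{2n}$, $\mathrm{Spin}_{2n}$ or $E_6$, and $\sigma$ is a pinned automorphism of order $\ell$. The coweights $\lambda,\mu$ remain dominant for $\tilde G$. It suffices to show that extension of structure group induces a surjection $\mathcal A^\lambda_\mu(\tilde G)\to\mathcal A^\lambda_\mu(G)$.

The $\sigma$-orbits in the affine diagram have size $1$ or $\ell$ and contain no edges. Label each free orbit by $t=0,\dots,\ell-1$, so that adjacent vertices of free orbits have equal labels.

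Each $\varphi_i$ is the product of the commuting $\varphi_{\tilde i}$ in its orbit. So restriction sends $(Q_{\tilde i},R_{\tilde i})$ to $(Q_i,R_i)$. On expansions, it substitutes $w_b,u_b$ for all their lifts. This substitution is valid because, by (2), the coefficients have no poles along diagonals of nonadjacent colours.

Given a dominant $m$, put $\tilde m_{b,t}=\lfloor(m_b+t)/\ell\rfloor$ over free orbits and $\tilde m_b=m_b$ over fixed vertices. The functions $n\mapsto\lfloor(n+t)/\ell\rfloor$ are nondecreasing and have sum $n$. Hence

$$\sum_t|\tilde m_{b,t}-\tilde m_{c,t}|=|m_b-m_c|,$$

$$\sum_t\min(\tilde m_{b,t},\tilde m_{c,t})=\min(m_b,m_c),\qquad\sum_t\min(\tilde m_{b,t},n)=\min(m_b,\ell n).$$

For a free orbit $i$ adjacent to a fixed vertex $j$, we have $(a_{ij},a_{ji})=(-\ell,-1)$. These identities therefore show that $c_{\tilde m}$ restricts to $\pm c_m$.

Within a colour, each set $\{m\ge n\}$ is a set of the same form for one of the lifts. So $\mathbb C[\tilde w]^{\mathfrak S_{\tilde m}}\to\mathbb C[w]^{\mathfrak S_m}$ is surjective.

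Finally, in each colour the convex hull of the orbit of $m$ is the Minkowski sum of the corresponding polytopes for the lifts. A vertex of a Minkowski sum decomposes uniquely. Thus $M_{\tilde m,\tilde h}$ restricts to an element $\pm M_{m,h}$, where $h$ is the restriction of $\tilde h$. These elements span, by Proposition 1(iii). This proves Proposition 5. ∎

## 6. Proof of Theorem A

Propositions 3 and 4 give the nonemptiness criterion, part 1, and the isomorphism $\mathcal A^\lambda_\mu\cong\mathcal A(\mathbf v,\lambda)$.

By [BFG, §§4–6], the Uhlenbeck space is affine, and $E\mapsto E_V$ extends to a morphism from it to the affine ADHM variety. Hence

$$\mathcal G^\lambda_\mu\subset\mathbb C[\mathcal U^\lambda_\mu]\subset\mathcal A^\lambda_\mu.$$

By Proposition 5 both inclusions are equalities. This proves normality and part 3. Part 4 was computed at the end of §4. It also follows that the algebra is positively graded, with finite-dimensional graded pieces.

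It remains to match the Poisson brackets. We use Moser's argument, as in [Nam].

The form $\omega_0$ of [Sp] is defined by Serre duality and $dx\wedge dy$, so it has weight $q$. In the Coulomb bracket, $\{w_b,\mathsf u_b\}$ is a nonzero constant multiple of $\mathsf u_b$, and the other brackets of coordinates vanish. So this bracket is generically nondegenerate and, by (6), has weight $q^{-1}$.

Its Pfaffian paired with $\omega_0^{|\mathbf v|}$ is a nonzero regular function of degree zero, hence a nonzero constant. The Coulomb bracket therefore comes from a symplectic form $\omega_1$ of weight $q$ on $\mathrm{Bun}^\lambda_\mu$.

Put $\omega_s=(1-s)\omega_0+s\omega_1$. For the same reason, $\omega_s^{|\mathbf v|}=c(s)\,\omega_0^{|\mathbf v|}$, where $c$ is a polynomial with $c(0)c(1)\ne0$. Contraction with the Euler vector field gives a $1$-form $\eta$ of weight $q$ with $d\eta=\omega_1-\omega_0$.

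Choose a path from $0$ to $1$ in $\mathbb C$ that avoids the zeros of $c$. Along it, define vector fields $\xi_s$ by $\iota_{\xi_s}\omega_s=-\eta$. Each $\xi_s$ is a torus-invariant derivation of $\mathcal A^\lambda_\mu$. Integrating on each finite-dimensional graded piece gives a torus-equivariant algebra automorphism that carries one bracket to the other. Composing with it makes the isomorphism Poisson, which completes part 2. ∎
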